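# Gapped ground states of low-rank tree tensor network operators in polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** A Hamiltonian whose interaction matrix is hierarchically semi-separable (HSS) has a compact representation as a tree tensor network operator (TTNO). We prove that, in the presence of a spectral gap, this structure also makes the ground state tractable. If a few-body Hamiltonian has bounded strength per site, bounded TTNO rank, and a unique gapped ground state, then this state obeys an area law and can be computed in deterministic polynomial time. The dimension tree is arbitrary, the couplings need not decay, and the interaction across a cut may have extensive norm. For gapped chains with Kac-normalized couplings $|i-j|^{-\alpha}$, the same algorithm takes quasi-polynomial time for every $\alpha\ge0$, including the Coulomb exponent.

## 1. Introduction

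Tensor network methods store the state of a system of $d$ sites as a matrix product state (MPS) or, more generally, as a tree tensor network (TTN). They are efficient only if both the Hamiltonian and the state have small ranks. For pairwise Hamiltonians
$$
H=\sum_{i=1}^d\mathcal D^{(i)}+\sum_{i<j}\beta(i,j)\,\mathcal A^{(i)}\mathcal A^{(j)},\tag{1.1}
$$
the first requirement is well understood. Ceruti, Kressner, and Sulz [7] showed that the interaction has TTNO rank at most $k+2$ if the matrix $\beta$ has HSS rank $k$. This makes a single application of $H$ cheap. It leaves open whether the ground state has small ranks, and whether an algorithm can find it.

Known answers to these questions rely on geometric locality or on small couplings. For gapped chains with short-range interactions, Hastings [11] proved an area law and Landau, Vazirani, and Vidick [17] gave a polynomial-time algorithm; see also [4]. Abrahamsen [1] extended both results to trees of fractal dimension below two. For chains with couplings bounded by $|i-j|^{-\alpha}$ and $\alpha>2$, an area law is proved in [16] and the existence of MPS approximations of polynomial rank in [13]. In all these settings the interaction across a cut has bounded norm, a condition that also underlies the singular value estimates in [14]. Kim and Kuwahara [12] go beyond it when every coupling tends to zero as $d\to\infty$, and obtain polylogarithmic entropy bounds. None of this covers bounded HSS rank. A nearest-neighbor chain with an additional coupling $\beta(i,j)=1/d$ already has couplings of order one and an interaction of norm proportional to $d$ across the middle cut. Moreover, a low-rank interaction and a gap do not by themselves limit entanglement [2].

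Our main contribution is to show that the rank of the operator controls the complexity of its ground state. Suppose that each term of $H$ acts on a bounded number of sites, that the strength per site and the TTNO rank are bounded, and that the ground state is unique with a gap bounded from below. Then the singular values of the ground state decay algebraically, uniformly in $d$ (Theorem 4.3). A TTN approximation with error $\varepsilon$ can be computed in $(d/\varepsilon)^{O(1)}$ operations, without an initial guess (Theorem 5.3). For Kac-normalized power-law couplings, whose HSS ranks grow with $d$, we obtain the cost $\exp(O(\log^3(d/\varepsilon)))$ for every $\alpha\ge0$. One constant in these results comes from a compactness argument and is not explicit.

The proof has three parts.

- We show that the operators near a cut generate an injective von Neumann algebra as $d\to\infty$. A theorem of Connes then yields bounded ranks at fixed accuracy. The idea of playing injectivity against a spectral gap goes back to [9].
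- To reach high accuracy, we test the eigenvalue equation with a vector whose singular values have been reweighted. This device is used for bounded interactions in [19, §3], where it refines [3]. We combine it with an optimized localization of the collective variables, which allows interactions of extensive norm.
- The algorithm builds candidate subspaces from the leaves to the root and enumerates boundary data, as in [17]. Its only solver is the truncated power method, whose analysis we adapt from the sparse case [8, 22].

Section 2 collects notation and basic estimates. Sections 3 and 4 treat low-rank approximation at fixed and at high accuracy. Section 5 contains the algorithm and the main theorem. In Section 6, we return to (1.1) and discuss the assumptions.

## 2. Few-body Hamiltonians on dimension trees

### 2.1. Notation and assumptions

Each site carries the space $\mathbb C^n$. For a partition of the sites into $A$ and $B$, called a *cut*, we regard a vector in $\mathcal H_A\otimes\mathcal H_B$ as a matrix. This defines its rank, its singular values, and its Schatten norms $\|\cdot\|_p$. The rank of an operator across the cut is the least number of products $X\otimes Y$ that sum to it. A tensor or operator has TTN or TTNO rank at most $k$ on a binary dimension tree $\bar\tau$ if and only if it has rank at most $k$ across each cut $A=L(\tau)$, where $L(\tau)$ is the set of leaves below the node $\tau$; see [7, §2].

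Fix an orthogonal basis of $\mathbb C^{n\times n}$ that contains $I$ and consists of Hermitian matrices of spectral norm one. A *string* $P$ is a Kronecker product of $d$ basis matrices. We write $i\in P$ if its $i$th factor is not $I$. An operator $F=\sum_PF_PP$ is *$m$-body* if all its strings contain at most $m$ sites. We set
$$
s_i(F)=\sum_{P\ni i}|F_P|,\qquad |F|_p=\big\|(s_i(F))_i\big\|_{\ell^p}.
$$
Thus $|F|_\infty$ is the strength per site. We have $|F|_\infty^2\le|F|_2^2\le|F|_1|F|_\infty$, and $\|F\|\le|F|_1$ if $F$ is traceless.

Throughout, $H$ is Hermitian with a unique normalized ground state $\psi$, ground energy $E_0$, and gap at least $\Delta$. We consider two classes.

**(R)** $H$ is $m$-body and $|H|_\infty\le g$. A cut is *admissible* if $H$ has rank at most $k$ across it.

**(P)** For some $\alpha\ge0$,
$$
H=\sum_{i<d}h_{i,i+1}+\frac1{c_\alpha}\sum_{i<j}\frac1{|i-j|^{\alpha}}\sum_{\mu=1}^q\mathcal A_\mu^{(i)}\mathcal B_\mu^{(j)},\qquad c_\alpha=\sum_{l=1}^dl^{-\alpha}.
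$$
The nearest-neighbor terms and the single-site factors are Hermitian, have norm at most one, and may depend on the site. A cut is *admissible* if $A$ is an interval.

Constants $C,c>0$ depend on $n,m,k,g/\Delta$ in case (R) and on $n,q,\alpha,\Delta$ in case (P), but never on $d$. In the proofs we rescale $H$ so that $\Delta=1$ and write $M=H-E_0\ge I-\psi\psi^*$. We abbreviate $\langle F\rangle=\langle\psi,F\psi\rangle$ and call $F$ *centered* if $\langle F\rangle=0$.

### 2.2. Commutators and fluctuations

For an $m$-body operator $K$, the symmetric matrix $\Gamma^K(i,j)=\sum_{P\ni i,j}|K_P|$ has row sums at most $m|K|_\infty$. For an arbitrary operator $X$, let $\partial_i(X)$ be the largest value of $\|[X,O]\|$ over operators $O$ on site $i$ with $\|O\|\le1$. Note that $\partial_i(F)\le2s_i(F)$. The last inequality below is the Lieb–Robinson bound [18].

**Lemma 2.1.** *Let $K$ be Hermitian and $m$-body, and let $F$ be $l$-body. With $C=C(n,m)$, the following hold.*

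*(i) The commutator $[F,K]$ is $(l+m)$-body and $|[F,K]|_p\le Cl\,|K|_\infty|F|_p$.*

*(ii) $\|[F,K]\|\le2\sum_is_i(F)s_i(K)$ and $|[F,K]|_1\le Cl\sum_is_i(F)s_i(K)$.*

*(iii) $\|[X,F]\|\le\sum_i\partial_i(X)s_i(F)$, and $\partial(e^{\mathrm itK}Xe^{-\mathrm itK})\le e^{2|t|\Gamma^K}\partial(X)$ entrywise.*

*Proof.* Strings commute unless they overlap. The commutator of a string of $F$ with a string of $K$ has absolute coefficient sum at most $C$ and is supported in their union. This gives (ii). It also gives
$$
s_i([F,K])\le C\Big(l|K|_\infty s_i(F)+\sum_j\Gamma^K(i,j)s_j(F)\Big),
$$
which implies (i).

The first part of (iii) is the Leibniz rule. For the second, let $X(t)=e^{\mathrm itK}Xe^{-\mathrm itK}$, let $O$ act on site $i$, and let $K_i$ consist of the strings of $K$ that contain $i$. The derivative of $[X(t),O]$ is $\mathrm i[K-K_i,[X(t),O]]+\mathrm i[[K_i,X(t)],O]$. The first term generates a norm-preserving flow. The second has norm at most $2\|O\|\sum_j\Gamma^K(i,j)\partial_j(X(t))$. Gronwall's lemma completes the proof. ∎

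By (i), the commutator series for $e^{\mathrm itK}Fe^{-\mathrm itK}$ converges in $|\cdot|_p$, uniformly in $d$, for $|t|\le c/|K|_\infty$. This range does not depend on $l$.

We will also need Hamiltonians with one auxiliary site of arbitrary dimension. An *augmented Hamiltonian* with ground state $\psi$ is an operator
$$
M=K\otimes I+I\otimes h+\sum_jF'_j\otimes b_j,\qquad |K|_\infty+\sum_j|F_j'|_2\|b_j\|\le C,\tag{2.1}
$$
such that $M\psi=0$ and $M\ge\frac12(I-\psi\psi^*)$. All factors are Hermitian, $K$ and $F'_j$ are $m$-body, and $h,b_j$ act on the auxiliary site. The operator $H-E_0$ is an example. If $y_1,y_2,\dots$ are $l$-body operators on the ordinary sites with $|y_a|_2\le1$, then Lemma 2.1(i) and (ii) give
$$
\|[y_j,\dots,[y_2,[y_1,M]]\dots]\|\le j!\,C_l^j\qquad(j\ge2).\tag{2.2}
$$
This implies a concentration estimate of the type found in [15].

**Lemma 2.2.** *Let $M$ be an augmented Hamiltonian. Let $y,y_1,\dots,y_j$ be centered Hermitian $l$-body operators on the ordinary sites, with $|\cdot|_2\le1$. Then $\langle e^{c_l|y|}\rangle\le C_l$ and $\|y_1\cdots y_j\psi\|\le C_{l,j}$.*

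*Proof.* For small real $\theta$, the Hermitian part of $e^{\theta y}Me^{-\theta y}$ is $M+O(\theta^2)$ by (2.2). The conjugated operator annihilates $\varphi=e^{\theta y}\psi$, so $\langle\varphi,M\varphi\rangle\le C\theta^2\|\varphi\|^2$. For $Z(\theta)=\langle e^{\theta y}\rangle$, the gap now gives $(1-C\theta^2)Z(2\theta)\le Z(\theta)^2$. We iterate this inequality and use $2^i\log Z(2^{-i}\theta)\to\theta\langle y\rangle=0$ to obtain $\log Z(\theta)\le C\theta^2$. This proves the first claim.

The symmetrized product of $y_1,\dots,y_j$ is a linear combination of powers $(\pm y_1\pm\dots\pm y_j)^j$. Reordering the factors produces shorter products containing commutators, which are bounded in norm and in $|\cdot|_2$. The second claim follows by induction on $j$. ∎

### 2.3. Splittings

A *splitting* of a Hermitian $m$-body operator $K$ across a cut is a representation
$$
K=K^A+K^B+\sum_aF_a\otimes G_a
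$$
with Hermitian $m$-body operators $K^A,F_a$ on $A$ and $K^B,G_a$ on $B$. Its *weights* are
$$
w_a=\max\{|F_a|_1|F_a|_\infty,\ |G_a|_1|G_a|_\infty\}.
$$

**Lemma 2.3.** *If $K$ has rank at most $k$ across the cut, it has a splitting with at most $k$ products of traceless factors such that*
$$
w_a\le m\sqrt k\,|K|_\infty,\qquad s_i(F_a)|G_a|_1\le m\sqrt k\,s_i(K).
$$
*Up to an additive constant, each $F_a$ is obtained by applying a linear functional to the $B$ factor of $K$.*

*Proof.* Let $K^A$ and $K^B$ collect the strings that do not cross the cut. Write the remainder as $\sum_{P\neq I}P\otimes G^P$. The traceless operators $G^P$ span a real space of dimension at most $k$. By John's theorem, each of the norms $|\cdot|_1$ and $|\cdot|_\infty$ on this space is within a factor $\sqrt k$ of a Euclidean norm. Choose a basis $(G_a)$ that is orthogonal for both Euclidean norms. Its coordinate functionals satisfy $|\gamma_a(G)|\,|G_a|_p\le\sqrt k\,|G|_p$ for $p=1,\infty$.

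Set $F_a=\sum_P\gamma_a(G^P)P$. The case $p=1$ gives the bound on $s_i(F_a)|G_a|_1$. For suitable signs, we have $|F_a|_1\le m\gamma_a(\sum_P\pm G^P)$. Since $|\sum_P\pm G^P|_\infty\le|K|_\infty$, the case $p=\infty$ gives $|F_a|_1|G_a|_\infty\le m\sqrt k|K|_\infty$. Multiply the two bounds and rescale $F_a,G_a$ reciprocally so that the two entries in the maximum agree. ∎

**Lemma 2.4.** *For both classes, $H$ has a splitting across every admissible cut with $\sum_aw_a\le C$. Except in case (P) with $\alpha=1$, the terms can be ordered so that*
$$
\sum_{a>N}w_a\to0\quad\text{as }N\to\infty,\text{ uniformly in }H\text{ and in the cut}.\tag{2.3}
$$
*In case (P), all $F_a,G_a$ are one-body. Moreover, the coefficient matrix $(H_{P\otimes P'})$ can be approximated entrywise within $\delta\le\frac12$ by a matrix of rank at most $C\log d\,\log(1/\delta)$.*

*Proof.* Case (R) follows from Lemma 2.3. In case (P), the nearest-neighbor terms contribute a bounded number of products of bounded weight.

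At one end of the interval, let $x,y\in\{\frac12,\frac32,\dots\}$ be the distances to the cut of two sites on opposite sides. For $L=\frac12,1,2,4,\ldots\le d$, the region $L\le\max(x,y)<2L$ consists of three squares of side $L$. Their centers satisfy $x_0+y_0\ge2L$. On each square, expand $(x+y)^{-\alpha}$ in the variables $2(x-x_0)/L$ and $2(y-y_0)/L$, which lie in $[-1,1]$. The coefficients of total degree $l$ have absolute sum at most
$$
(2L)^{-\alpha}\Big|\binom{-\alpha}{l}\Big|2^{-l}\le CL^{-\alpha}(2/3)^l.
$$
Each monomial yields $q$ products of one-body operators, each factor acting on at most $2L$ sites. The terms belonging to $(L,l)$ therefore have total weight at most $Cc_\alpha^{-1}L^{1-\alpha}(2/3)^l$.

Now $\sum_LL^{1-\alpha}\le Cc_\alpha$. For $\alpha\ne1$, the summands decay geometrically away from the smallest or the largest scale, which gives (2.3). Truncating at degree $l$ gives rank at most $l+1$ on each square, which proves the last claim. ∎

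We fix these splittings and center all $F_a$ and $G_a$. This does not change the weights, and it gives
$$
M=H_A+H_B+\sum_aF_a\otimes G_a.\tag{2.4}
$$
Up to constants, $H_A$ and $H_B$ are partial expectations of $H$ in the reduced states of $\psi$. Hence their strength per site is at most $|H|_\infty$. Define
$$
K_A=H_A+\sum_aF_a^2,\qquad K_B=H_B+\sum_aG_a^2,\qquad Q=\frac12\sum_a\big(F_a^2+G_a^2+(F_a-G_a)^2\big).
$$
A centered $F$ satisfies $|F^2|_\infty\le C|F|_1|F|_\infty$. Together with Lemma 2.2, this shows that
$$
K_A+K_B=M+Q\ge0,\qquad |K_A|_\infty+|K_B|_\infty\le C,\qquad\|(K_A+K_B)\psi\|=\|Q\psi\|\le C.\tag{2.5}
$$
After moving a constant from one side to the other, we may assume $K_A\ge0$ and $K_B\ge0$.

## 3. Low-rank approximation: Fixed accuracy

### 3.1. An injective algebra

A von Neumann algebra $N\subset B(\mathcal K)$ is *injective* if there is a norm-one projection from $B(\mathcal K)$ onto $N$. We use the following standard results; see [5, Chapters 2, 3, and 9] and [9].

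- **(F1)** Matrix algebras over commutative $C^*$-algebras are nuclear. A $C^*$-algebra is nuclear if each finite subset lies arbitrarily close to a nuclear subalgebra. A nuclear $C^*$-algebra of operators generates an injective von Neumann algebra.
- **(F2)** $N$ is injective if and only if its commutant $N'$ is injective.
- **(F3)** If $N$ is injective, the map $\sum X_j\otimes Y_j\mapsto\sum X_jY_j$, with $X_j\in N$ and $Y_j\in N'$, is continuous for the operator norm on $\mathcal K\otimes\mathcal K$. Being a $*$-homomorphism, it then preserves positivity.

Consider a sequence of systems, each with a cut and a unit vector $\psi$. We suppress the sequence index $\nu$ and take limits along a free ultrafilter. Let $\mathfrak g_p(A)$ be the set of sequences of Hermitian operators on $A$ that are $l$-body for some fixed $l$ and bounded in $|\cdot|_p$.

Fix $p\in\{1,2\}$ and any $K_A\in\mathfrak g_\infty(A)$. Let $\mathcal G_A$ be the group generated by all $e^{\mathrm itK_A}$ with $t\in\mathbb R$ and all $e^{\mathrm iF}$ with $F\in\mathfrak g_p(A)$. Define $\mathcal G_B$ in the same way. Let $\mathcal V$ be the span of the sequences $(X\otimes Y)\psi$ with $X\in\mathcal G_A$ and $Y\in\mathcal G_B$. Finally, let $\mathcal K$ be the closure of $\mathcal V$ in the ultraproduct Hilbert space, whose inner product is $\lim\langle\cdot,\cdot\rangle$.

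**Lemma 3.1.** *The von Neumann algebra $N_A$ generated by $\mathcal G_A$ on $\mathcal K$ is injective.*

*Proof.* Let $\mathfrak A$ be the closure, in the norm $\sup_\nu\|\cdot\|$, of the complex span of the bounded sequences in $\mathfrak g_1(A)$. This is the $C^*$-algebra generated by the $e^{\mathrm iF}$ with $F\in\mathfrak g_1(A)$.

*Step 1: the image of $\mathfrak A$ in $B(\mathcal K)$ is nuclear.* Take finitely many bounded $X\in\mathfrak g_1(A)$ and $\zeta>0$. For each $\nu$, number the sites so that $\sigma_i=\sum_Xs_i(X)$ is nonincreasing, padding with idle sites if necessary. Since $\sum_i\sigma_i\le C$, there is $N$ with $\sum_{i>N}\lim\sigma_i<\zeta$. Hence there are $N_\nu\to\infty$ with $\sum_{N<i\le N_\nu}\sigma_i\le\zeta$.

Deleting the strings that meet $(N,N_\nu]$ changes each $X$ by at most $\zeta$. What remains has the form $\sum_PP\otimes X^P$, where $P$ acts on the first $N$ sites and $X^P$ on the sites beyond $N_\nu$. We have $|X^P|_1\le C$ and $|X^P|_\infty\le C/N_\nu$. By Lemma 2.1(ii), all these Hermitian operators $X^P$ commute in the limit. The claim follows from (F1).

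*Step 2: for every $K\in\mathfrak g_\infty(A)$, conjugation by $e^{\mathrm itK}$ preserves $\mathfrak A$ and is pointwise norm-continuous in $t$.* For small $|t|$, this follows from the convergence of the commutator series in $|\cdot|_1$. The group property extends it to all $t$.

*Step 3: commutators.* Write $F(t)=e^{\mathrm itK_A}Fe^{-\mathrm itK_A}$. Let $\bar{\mathfrak g}$ be the closure of $\mathfrak g_2(A)$ in the seminorm $\sup_\nu\|\partial(\cdot)\|_{\ell^2}$. For small $|t|$, the commutator series shows that $F\mapsto F(t)$ maps $\mathfrak g_2(A)$ into $\bar{\mathfrak g}$. By Lemma 2.1(iii), this map is continuous for the seminorm. It therefore preserves $\bar{\mathfrak g}$ for small $|t|$, and hence for all $t$.

By Lemma 2.1(ii) and (iii), $[X,F']\in\mathfrak A$ whenever $X\in\bar{\mathfrak g}$ and $F'\in\mathfrak g_2(A)$. Let $X=F(t)$ and $X'=F'(t')$ with $F,F'\in\mathfrak g_2(A)$. By Step 2, we have $[X',X]\in\mathfrak A$, and both $e^{\mathrm isX}$ and $e^{\mathrm isX'}$ normalize $\mathfrak A$. Consequently
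$$
e^{\mathrm iX'}Xe^{-\mathrm iX'}=X+Y,\qquad Y=\mathrm i\int_0^1e^{\mathrm isX'}[X',X]e^{-\mathrm isX'}\,ds\in\mathfrak A.
$$
The group commutator of $e^{\mathrm iX'}$ and $e^{\mathrm iX}$ equals $e^{\mathrm i(X+Y)}e^{-\mathrm iX}$. Its Dyson series shows that it lies in $\mathfrak A$.

*Step 4: conclusion.* Suppose that a family of unitaries normalizes an injective algebra $N$ and induces commuting automorphisms of $N'$. Averaging with an invariant mean on the resulting abelian group gives a norm-one projection from $N'$ onto the fixed points. These form the commutant of the algebra generated by $N$ and the unitaries. That algebra is therefore injective by (F2).

Start with the injective algebra generated by $\mathfrak A$. If $p=2$, adjoin all $e^{\mathrm iF(t)}$ with $F\in\mathfrak g_2(A)$, which is permitted by Step 3. Then adjoin the unitaries $e^{\mathrm itK_A}$. The result is $N_A$. ∎

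**Lemma 3.2.** *Suppose that $\langle\xi,(|K_A|+|K_B|)\xi\rangle$ is a bounded sequence for each $\xi\in\mathcal V$. Let $Z$ be a fixed, formally self-adjoint linear combination of operators $X\otimes Y$. Here each $X$ is a product of elements of $\mathcal G_A$ and Schwartz functions of $K_A$, and each $Y$ has the same form on $B$. If $\lim\langle Z\rangle<0$, then there are $r$ and $\xi_s,\xi_s'\in\mathcal V$ such that*
$$
\varrho=\sum_{s,t=1}^r\operatorname{tr}_B(\xi_s\xi_t^*)\otimes\operatorname{tr}_A(\xi'_s\xi_t'^*)\quad\text{satisfies}\quad\lim\operatorname{tr}(\varrho Z)<0.
$$
*For every $\nu$, the matrix $\varrho$ is a sum of matrices $vv^*$ with $v$ of rank at most $r$.*

*Proof.* The assumption makes $t\mapsto e^{\mathrm itK_A}\xi$ continuous, uniformly in $\nu$. By Fourier inversion, Schwartz functions of $K_A$ therefore act on $\mathcal K$ as elements of $N_A$. Likewise, the factors $Y$ act on $\mathcal K$, and they commute with $N_A$.

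The operator $Z$ is not positive on $\mathcal K$. By Lemma 3.1 and (F3), the corresponding operator on $\mathcal K\otimes\mathcal K$ is not positive either. By density, it has negative expectation in some $\sum_{s\le r}\xi_s\otimes\xi_s'$ with factors in $\mathcal V$. This expectation is $\lim\operatorname{tr}(\varrho Z)$. Expanding the two partial traces in orthonormal bases gives the last claim. ∎

### 3.2. Low-energy vectors of bounded rank

**Proposition 3.3.** *For each $\eta>0$ there is $r$ such that, for every $H$ in the given class and every admissible cut, some unit vector $v$ of rank at most $r$ satisfies $\langle v,Mv\rangle\le\eta$.*

*Proof.* Otherwise there is a sequence of systems such that the $\nu$th has no such vector of rank at most $\nu$. Put $f(x)=e^{-x^2/L^2}$, with a constant $L$ to be chosen.

*Case 1: (2.3) holds.* We use Lemma 3.2 with $p=2$ and with $K_A,K_B$ from (2.5). For $F\in\mathfrak g_2(A)$, positivity of $K_A$ and Taylor's formula give
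$$
e^{-\mathrm iF}K_Ae^{\mathrm iF}\le e^{-\mathrm iF}K_Ae^{\mathrm iF}+e^{\mathrm iF}K_Ae^{-\mathrm iF}\le2K_A+\|[F,[F,K_A]]\|.
$$
The last norm is bounded, and so is $\langle K_A\rangle$. The same holds on $B$, so the hypothesis of the lemma is satisfied.

Let $y$ run through $F_a$, $G_a$, and $F_a-G_a$ for $a\le N$, and set
$$
Q_\theta=\sum_y\theta^{-2}(I-\cos\theta y).
$$
Then $0\le Q_\theta\le Q$. Lemma 2.2 gives $\langle Q-Q_\theta\rangle\le C\theta^2+C\sum_{a>N}w_a$. Fix $\theta$ and $N$ so that this is at most $\eta/4$. Then $M_\theta=K_A+K_B-Q_\theta$ satisfies $M_\theta\ge M$ and $\langle M_\theta\rangle\le\eta/4$.

Let $\Phi=f(K_A)\otimes f(K_B)$. By (2.5), $\|\psi-\Phi\psi\|\le C/L$. Moreover, $\Phi(K_A+K_B)\Phi\le K_A+K_B$, and $Q_\theta$ is bounded uniformly in $\nu$. For large $L$, the operator $Z=\Phi(M_\theta-\eta)\Phi$ therefore satisfies $\langle Z\rangle\le-\eta/2$. It has the form required by Lemma 3.2, because each $e^{\mathrm i\theta y}$ is a product across the cut.

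For some fixed $r$ and arbitrarily large $\nu$, we thus obtain $v$ of rank at most $r$ with $\langle\Phi v,(M-\eta)\Phi v\rangle<0$. Since $\Phi v$ also has rank at most $r$, this is a contradiction.

*Case 2: class (P) with $\alpha=1$.* Here $d\to\infty$, because ranks are at most $n^d$. Write (2.4) as $M=H_A+H_B+V+R$, where $V$ is the nearest-neighbor part. The Coulomb part $R$ is a sum of at most $2q$ expressions $\sum_{i\in A,j\in B}\beta_{ij}x_i\otimes x_j'$. The factors are centered, bounded single-site operators, and $|\beta_{ij}|\le C/(|i-j|\log d)$. Hence $\|\beta\|_F\to0$. We normalize $\langle H_A\rangle=0$ and establish three facts.

(a) *The vectors $H_A\psi$ and $H_B\psi$ are bounded.* By the gap,
$$
\|H_A\psi\|^2\le\tfrac12\big|\langle[H_A,[H_A,M]]\rangle\big|\le\sum_a\big|\langle[H_A,[H_A,F_a]]\otimes G_a\rangle\big|.
$$
Each summand is a covariance, since $G_a$ is centered. By Lemmas 2.1 and 2.2, it is at most $Cw_a$. The variance of $H_B$ is bounded in the same way, and its mean $-\langle V+R\rangle$ is bounded by Lemma 2.2.

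(b) *For centered one-body $F$ on $A$, we have $\|Fe^{\mathrm itH_A}\psi\|\le Ce^{C|t|}|F|_2$.* Put $F_t=e^{-\mathrm itH_A}Fe^{\mathrm itH_A}$. Since $M\psi=0$,
$$
\frac{d}{dt}\,e^{\mathrm itM}F_t\psi=\mathrm ie^{\mathrm itM}\sum_a\big([F_a,F_t]\otimes G_a\big)\psi.
$$
By Lemmas 2.1(iii) and 2.2, this has norm at most $Ce^{C|t|}|F|_2$. Integration gives the claim.

(c) *We have $\langle R\rangle\to0$.* Given $\zeta\in(0,1)$, choose a sine polynomial $\chi$ with $|\chi(x)-1|\le\zeta x$ for $x\ge1$. To obtain one, approximate uniformly a continuous odd periodic function that is bounded by $1$ and equals $1$ on $[1,3/\zeta]$. The vectors $F_a\psi$ and $G_a\psi$ are orthogonal to $\psi$, and their energies are at most $Cw_a$ by (2.2). Therefore
$$
\langle R\rangle=\sum\beta_{ij}\operatorname{Re}\langle x_i\psi,\chi(M)x_j'\psi\rangle+O(\zeta).
$$
With $x_i(t)=e^{\mathrm itM}x_ie^{-\mathrm itM}$, we have
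$$
4\big|\operatorname{Re}\langle x_i\psi,\sin(tM)x_j'\psi\rangle\big|=\big|\langle[x_i(t)-x_i(-t),x'_j]\rangle\big|\le C\,\big(e^{2|t|\Gamma^H}\big)_{ij}.
$$
The $A\times B$ block of $\Gamma^H$ has bounded Frobenius norm. The same holds for $e^{2|t|\Gamma^H}$ at fixed $t$, as one sees by taking the commutator with the indicator of $A$. By Cauchy–Schwarz, $|\langle R\rangle|\le C_\zeta\|\beta\|_F+C\zeta$, which proves (c).

Now use Lemma 3.2 with $p=1$ and with $H_A,H_B$ in place of $K_A,K_B$. Its hypothesis follows from (a), because $[H_A,e^{\mathrm iF}]$ is bounded for $F\in\mathfrak g_1(A)$. Let $\Phi=f(H_A)\otimes f(H_B)$ and $Z=\Phi(H_A+H_B+V-\eta)\Phi$. By (a) and (c), $\lim\langle Z\rangle=-\eta+O(1/L)$, which is negative for large $L$. We obtain $\varrho$ with $\lim\operatorname{tr}(\varrho Z)<0$.

It remains to add $R$ back. Each element of $\mathcal G_A$ has the form $Xe^{\mathrm isH_A}$ with $\|\partial(X)\|_{\ell^2}$ bounded. By Lemma 2.1(iii), the estimate (b) thus extends from $\psi$ to every $\xi\in\mathcal V$, with a constant depending on $\xi$. Since $f$ has a Gaussian Fourier transform, $\|Ff(H_A)\xi\|\le C_\xi|F|_2$. By duality, the vectors $(\langle f(H_A)\xi_t,x_if(H_A)\xi_s\rangle)_i$ are bounded in $\ell^2$. The same holds on $B$. Hence $\operatorname{tr}(\varrho\,\Phi R\Phi)=O(\|\beta\|_F)\to0$.

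We conclude that $\lim\operatorname{tr}(\varrho\,\Phi(M-\eta)\Phi)<0$, which gives the same contradiction as in Case 1. ∎

### 3.3. Compression of the environment

**Proposition 3.4.** *There is a constant $r$ such that every admissible cut has a subspace $\mathcal E\subset\mathcal H_B$ of dimension at most $r$ with the following properties.*

*(i) After subtraction of its lowest eigenvalue, the compression of $H$ to $\mathcal H_A\otimes\mathcal E$ is an augmented Hamiltonian (2.1) with $K=H_A$ and $F_j'=F_j$.*

*(ii) Its ground state is within $1/50$ of $\psi$, up to a phase.*

*Proof.* Let $\Pi$ be the product of the spectral projections onto $K_A\le L$ and $K_B\le L$. By Proposition 3.3 and the gap, there is $v$ of rank at most $r=r(\zeta)$ with $\|v-\psi\|\le\zeta$. From $M\psi=0$, $M\le K_A+K_B$, and (2.5), we get
$$
\|M^{1/2}\Pi v\|\le\|(K_A+K_B)^{1/2}(\Pi v-\psi)\|\le\sqrt{2L}\,\zeta+C/\sqrt L.
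$$
Also $\|\Pi v-\psi\|\le\zeta+C/L$. Choose first $L$ and then $\zeta$ so that $\Pi v$ has Rayleigh quotient at most $10^{-4}$ for $M$. Let $\mathcal E$ be spanned by the singular vectors of $\Pi v$ on $B$ that belong to nonzero singular values.

The compression of $M$ has lowest eigenvalue at most $10^{-4}$. By interlacing, its second eigenvalue is at least $1$. This gives the required gap and, with $M\ge I-\psi\psi^*$, claim (ii).

Evaluating $K_A+K_B\ge\frac12\sum_aG_a^2$ in a ground state of $K_A$ gives $\sum_aG_a^2\le2K_B+C$. The compressions $b_a$ of the $G_a$ to $\mathcal E$ thus satisfy $\sum_a\|b_a\|^2\le r(2L+C)$. Since $\sum_a|F_a|_2^2\le C$, the bound in (2.1) follows by Cauchy–Schwarz. ∎

## 4. Low-rank approximation: High accuracy

In this section, $M$ is an augmented Hamiltonian with ground state $\psi$. We fix a cut with the auxiliary site on the side $B$ and assume that
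$$
\text{the squares of the }r\text{ largest singular values of }\psi\text{ sum to at least }\tfrac14.\tag{4.1}
$$

### 4.1. Reweighting singular values

Let $u=\sum_s\lambda_s\,a_s\otimes a_s'$ be a singular value decomposition with $0<\lambda_s\le1$. Let $0<\kappa\le\frac14$ and $T\in[1,\infty]$. With $f_s=\min\{\lambda_s^{-\kappa},T\}$, define
$$
\varphi=\sum_s\lambda_sf_s\,a_s\otimes a_s',\qquad v=\sum_s\lambda_sf_s^2\,a_s\otimes a_s'.\tag{4.2}
$$

**Lemma 4.1.** *(i) If $X$ acts on one side only, then $\langle v,Xu\rangle=\langle\varphi,X\varphi\rangle$. For $X$ on $A$ and $Y$ on $B$,*
$$
\big|\langle v,(X\otimes Y)u\rangle-\langle\varphi,(X\otimes Y)\varphi\rangle\big|\le\kappa\big(\|X\varphi\|\|Y\varphi\|+\|X^*\varphi\|\|Y^*\varphi\|\big).
$$
*(ii) If $\langle\varphi,M\varphi\rangle\le\|\varphi\|^2/64$, then $\|\varphi\|^2\le16r$.*

*Proof.* The first identity is immediate. In the bases of singular vectors, the difference in (i) equals $\sum_{s,t}\lambda_s\lambda_tf_s(f_s-f_t)X_{st}Y_{st}$. Write $\lambda$ for the larger of $\lambda_s,\lambda_t$, write $f$ for its weight, and write $\lambda e^{-x}$ for the smaller. The weight of the smaller lies in $[f,fe^{\kappa x}]$. Hence
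$$
\lambda_s\lambda_tf_s|f_s-f_t|\le\lambda^2f^2\,\kappa x\,e^{-(1-2\kappa)x}\le\kappa(\lambda_s^2f_s^2+\lambda_t^2f_t^2).
$$
The Cauchy–Schwarz inequality now gives (i).

In (ii), the gap shows that $\varphi/\|\varphi\|$ is within $\frac14$ of $\psi$, up to a phase. By (4.1), the squares of the $r$ largest singular values of $\varphi$ sum to at least $\|\varphi\|^2/16$. Each of them is at most one. ∎

### 4.2. Hamiltonians of bounded rank

**Proposition 4.2.** *Assume (4.1). Suppose that the sum in (2.1) has at most $k$ terms, and that $K$ and all $F'_j$ have rank at most $k+1$ across the cut. Then there are $C,\gamma>0$ such that, for every $D\ge1$, the vector $\psi$ is within $CD^{-\gamma}$ of a vector of rank at most $D$.*

*Proof.* Normalize $\|b_j\|=1$ and apply Lemma 2.3 to $K$ and to each $F'_j$. For the latter, scale the factors on $B$ to $|G|_1=1$. The second bound of that lemma then shows that the factors on $A$ are bounded in $|\cdot|_2$. We obtain
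$$
M=M_A+M_B+\sum_eX_e\otimes Y_e\tag{4.3}
$$
with a bounded number of terms. There is a list $y_1,\dots,y_l$, of bounded length, of one-sided Hermitian $m$-body operators with $|y_a|_2\le C$, such that:

- each $X_e$ belongs to the list;
- each $Y_e$ belongs to the list, or equals $b_j$, or equals $G\otimes b_j$ with $G$ traceless and $|G|_1=1$.

Shifting the $y_a$ by constants only changes $M_A$ and $M_B$. We begin with centered $y_a$.

Let $0<\theta,\kappa\le\frac14$ be small constants and put $p=2-2\kappa$. With $w(x)=(1+\mathrm i\theta x)^{-4}$, define
$$
W_z=w(y_1-z_1)\cdots w(y_l-z_l),\qquad z\in\mathbb R^l.
$$
This is an invertible contraction and a product across the cut. It tends to zero as $|z|\to\infty$, so some $z$ maximizes $\|W_z\psi\|_p$. Fix such a $z$, and put $W=W_z$ and $u=W\psi$. Define $\varphi,v$ by (4.2) with $T=\infty$. With $p'$ the dual exponent, we have
$$
\|\varphi\|^2=\|u\|_p^p=\|u\|_p\|v\|_{p'}.
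$$
In Steps 1–4, we write $y_a$ for $y_a-z_a$.

*Step 1: conjugation by $W$.* Call an operator *tame* if it and its iterated commutators with the $y_a$ are bounded, at each fixed order, uniformly in $d,z,\theta,\kappa$. Products of tame operators are tame. The commutators $[y_a,y_b]$ are tame, and hence so are the resolvents $\rho=(1+\mathrm i\theta y_a)^{-1}$. The $Y_e$ outside the list are tame. By (2.2), so are the commutators of $J_a=\mathrm i[M,y_a]$ with the $y_b$.

Consider the identity
$$
\rho X\rho^{-1}=X+\mathrm i\theta\rho[X,y_a].
$$
If all $[X,y_a]$ are tame, it shows by induction that conjugation with a product of at most $4l$ resolvents changes $X$ by $\theta$ times a tame operator. This applies to $X_e$, $Y_e$, $y_a$, and $J_a$. Applying the identity to $M$ and telescoping over the factors of $W$, we get
$$
WMW^{-1}=M+\theta\sum_aS_aJ_a+\theta S_0,\qquad\|S_0\|,\|S_a\|\le C.\tag{4.4}
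$$

*Step 2: $J_a^2\le C(M+I)$.* By Lemma 2.1(ii), $J_a$ differs from $J=\mathrm i[K,y_a]$ by a bounded operator. By (2.2), Taylor's formula applied to $e^{\mathrm isy_a}Me^{-\mathrm isy_a}\ge0$ gives
$$
M\ge sJ-C_0(s^2+1)\qquad\text{for all }s\in\mathbb R.
$$
Let $\chi_t=\pi^{-1/4}e^{-(J-t)^2/2}$. Take $s=t/(2C_0)$, multiply by $\chi_t$ on both sides, and integrate over $t$. This yields
$$
\int\chi_tM\chi_t\,dt\ge\frac{J^2}{4C_0}-C.
$$
In an eigenbasis of $J$, one sees that the left side is the average of $e^{\mathrm isJ}Me^{-\mathrm isJ}$ over a centered Gaussian $s$ of variance $\frac12$. Since $|J|_2\le C$, this average is at most $M+C$ by (2.2). This proves the claim.

*Step 3: $\|y_a\varphi\|\le C_\theta\|\varphi\|$.* Let $L_a=w(y_1)\cdots w(y_{a-1})$ and $\tilde y=L_ay_aL_a^{-1}$. This operator is one-sided. By Step 1, $\|\tilde y-y_a\|\le1$ for small $\theta$. We have the identity
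$$
x^2w(x)=\int g_t(x)\,w(x-t)\,dt,\qquad g_t(x)=\frac{x^2w(x)\,(1-\mathrm i\theta(x-t))^{-4}}{\int|w|^2}.
$$
Let $u_t$ be obtained from $u$ by replacing $z_a$ with $z_a+t$. The identity gives $\tilde y^2u=\int g_t(\tilde y)u_t\,dt$.

On the lines $\operatorname{Im}x=\pm2$, the resolvent of $\tilde y$ has norm at most one. The poles of $g_t$ satisfy $|\operatorname{Im}x|\ge4$. Cauchy's formula along these lines therefore gives $\int\|g_t(\tilde y)\|\,dt\le C_\theta$. By the choice of $z$, we have $\|u_t\|_p\le\|u\|_p$, and hence $\|\tilde y^2u\|_p\le C_\theta\|u\|_p$. Lemma 4.1(i) and Hölder's inequality now give
$$
|\langle\varphi,\tilde y^2\varphi\rangle|=|\langle v,\tilde y^2u\rangle|\le C_\theta\|\varphi\|^2.
$$
The left side is at least $\|y_a\varphi\|^2-2\|y_a\varphi\|\|\varphi\|-\|\varphi\|^2$, and the claim follows.

*Step 4: the energy of $\varphi$.* The operator $WMW^{-1}$ annihilates $u$. It again has the form (4.3), with $X_e,Y_e$ changed by $O(\theta)$ in norm. By Lemma 4.1(i) and Step 3,
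$$
|\langle\varphi,WMW^{-1}\varphi\rangle|\le C_\theta\kappa\|\varphi\|^2.
$$
Combining this with (4.4) and Step 2 gives
$$
(1-C\theta)\langle\varphi,M\varphi\rangle\le(C\theta+C_\theta\kappa)\|\varphi\|^2.
$$
Choose first $\theta$ and then $\kappa$ so small that Lemma 4.1(ii) applies. By maximality, $\|W_0\psi\|_p^p\le\|u\|_p^p\le16r$.

*Step 5: removing the weight.* We have $W_0^{-1}=T_A\otimes T_B$, where both factors are polynomials of bounded degree in the centered $y_a$. Let $\Pi_A$ be the spectral projection onto $T_AT_A^*\le t^2$. Then $\|\Pi_AT_A\|\le t$, and Lemma 2.2 gives $\|(I-\Pi_A)\psi\|\le\|T_A^*\psi\|/t\le C/t$. Define $\Pi_B$ in the same way. The vector
$$
\Pi_A\Pi_B\psi=(\Pi_AT_A\otimes\Pi_BT_B)W_0\psi
$$
is within $C/t$ of $\psi$ and has Schatten $p$-norm at most $Ct^2$. Its best rank-$D$ approximation thus has error at most $Ct^2D^{1/2-1/p}$. Taking $t=D^\gamma$ with $\gamma=\frac13(\frac1p-\frac12)$ completes the proof. ∎

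**Theorem 4.3.** *Let $H$ be $m$-body with $|H|_\infty\le g$, a unique ground state $\psi$, and gap at least $\Delta$. Across every cut at which $H$ has rank at most $k$, the singular values of $\psi$ satisfy*
$$
\Big(\sum_{s>D}\lambda_s^2\Big)^{1/2}\le CD^{-\gamma},\qquad D\ge1,
$$
*where $C,\gamma>0$ depend only on $n,m,k,g/\Delta$. In particular, the entanglement entropy is bounded independently of $d$, and so is a Rényi entropy of some order below one.*

*Proof.* Proposition 3.3 and the gap give (4.1). Apply Proposition 4.2 without an auxiliary site. The tail bound implies $\sum_s\lambda_s^{p}\le C$ for some $p<2$, which gives the entropy bounds. ∎

### 4.3. Power-law interactions

When the number of terms in the splitting is unbounded, a simpler argument gives a weaker rate.

**Proposition 4.4.** *Assume (4.1). Let $M=M_A+M_B+\sum_eX_e\otimes Y_e$ with Hermitian factors, where the $X_e$ are one-body and $\sum_e|X_e|_2\le C$. Suppose that each $Y_e$ either is one-body with $|Y_e|_2\le1$ or satisfies $\|Y_e\|\le1$. Then, for $\delta\le\frac12$, the vector $\psi$ is within $\delta$ of a vector of rank at most $\exp(C\log^3(1/\delta))$.*

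*Proof.* Center the one-body factors and use (4.2) with $u=\psi$ and $T=1/\delta$. Then $\|\varphi\|\ge1$. Moreover, $\varphi$ arises from $\psi$ by an operator of norm at most $1/\delta$, which may be placed on either side. Let $y$ be a centered one-sided one-body operator with $|y|_2\le1$. Splitting its spectrum at $|y|=t$ and using Lemma 2.2, we get
$$
\|y\varphi\|\le t\|\varphi\|+C\delta^{-1}e^{-ct}.
$$
Take $t=C\log(1/\delta)$. Since $M\psi=0$, Lemma 4.1(i) gives $\langle\varphi,M\varphi\rangle\le C\kappa\log^2(1/\delta)\|\varphi\|^2$.

For $\kappa=c/\log^2(1/\delta)$, Lemma 4.1(ii) yields $\|\varphi\|^2\le16r$. The singular values of $\psi$ below $\delta^{1/\kappa}$ therefore have square sum at most $16r\delta^2$. There are at most $\delta^{-2/\kappa}$ others. Replacing $\delta$ by $\delta/(4\sqrt r)$ completes the proof. ∎

## 5. Computing the ground state

Let $\bar\tau$ be a binary dimension tree for which every cut $A=L(\tau)$ is admissible. Let $r\ge n$ be as in Proposition 3.4. For $\tau\ne\bar\tau$, denote the compressed Hamiltonian from that proposition by $H_\tau$ and its ground state by $\psi_\tau$. At the root, we set $H_{\bar\tau}=H$ and $\psi_{\bar\tau}=\psi$. The algorithm does not know $H_\tau$. It will find an approximation among a list of candidates.

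### 5.1. Truncated power method

**Lemma 5.1.** *For $\delta\le\frac12$ and each node $\tau'$ of $\tau$, the vector $\psi_\tau$ is within $\delta$ of a vector of rank at most $D_0$ across $L(\tau')$. Here $D_0=C\delta^{-C}$ in case (R) and $D_0=\exp(C\log^3(1/\delta))$ in case (P).*

*Proof.* For $\tau'=\tau$, the rank is at most $r$. Otherwise, $\psi_\tau$ is within $1/25$ of $\psi_{\tau'}$, which has rank at most $r$ across $L(\tau')$. Hence (4.1) holds.

In case (R), the operators $H_A$ and $F_a$ in $H_\tau$ arise, up to constants, by applying a functional to $H$ outside $L(\tau)$. They thus have rank at most $k+1$ across $L(\tau')$, and Proposition 4.2 applies.

In case (P), the crossing terms are of two kinds. The first are the products of Lemma 2.4 for $L(\tau')$, with the second factors restricted to $L(\tau)$. The second are the terms $F_a\otimes b_a$, with $F_a$ restricted to $L(\tau')$. By Lemma 2.4 and (2.1), Proposition 4.4 applies. ∎

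Let $\mathcal T_D$ denote successive SVD truncation to rank $D$ at all nodes. The truncation at one node can be written as a projection on either side of its cut. It therefore does not increase the rank at any other node, and $\mathcal T_D(x)$ has TTN rank at most $D$.

**Lemma 5.2.** *Let $\Lambda\ge\max\{1,\|H\|\}$ and $a_0,\varepsilon\in(0,1)$. Set*
$$
\zeta=\frac{\varepsilon^2}{12\Lambda},\qquad\delta=\frac{a_0\zeta}{256\,d\Lambda},\qquad D=\Big\lceil\frac{D_0}{\delta^2}\Big\rceil,\qquad N=\Big\lceil\frac{32\Lambda}{a_0\zeta}\Big\rceil.
$$
*Let $\tilde H$ be Hermitian with $\|\tilde H-H_\tau\|\le2\delta$, and let $x_0$ be a unit vector with $|\langle\psi_\tau,x_0\rangle|\ge a_0$. Let $x_{j+1}$ be the normalization of $\mathcal T_D((3\Lambda-\tilde H)x_j)$. If a unit vector $x$ satisfies $\langle x,\tilde Hx\rangle\le\min_{j\le N}\langle x_j,\tilde Hx_j\rangle$, then $x$ is within $\varepsilon$ of $\psi_\tau$ up to a phase. Its energy for $H_\tau$ exceeds the minimum by at most $\varepsilon^2/4$.*

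*Proof.* Let $E$ be the lowest eigenvalue of $H_\tau$ and put $S=(3\Lambda-H_\tau)/(3\Lambda-E)$. Then $S\psi_\tau=\psi_\tau$, and the other eigenvalues of $S$ lie in $[\frac12,1-\frac1{8\Lambda}]$. Applying $S$ and normalizing thus raises an overlap $a$ with $\psi_\tau$ to at least $a+a(1-a^2)/(16\Lambda)$. Using $\tilde H$ in place of $H_\tau$ lowers the result by at most $4\delta$.

Consider one truncation $y\mapsto y'$. We have $\|y'\|\le\|y\|$ and $\|y-y'\|\le\|y\|$, and the largest singular value of $y-y'$ is at most $\|y\|/\sqrt D$. By Lemma 5.1, $\psi_\tau$ is within $\delta$ of a vector of nuclear norm at most $\sqrt{D_0}$. Hence $|\langle\psi_\tau,y-y'\rangle|\le2\delta\|y\|$. There are fewer than $2d$ nodes, so the overlaps $o_j=|\langle\psi_\tau,x_j\rangle|$ satisfy
$$
o_{j+1}\ge o_j+\frac{o_j(1-o_j^2)}{16\Lambda}-8d\delta.
$$
As long as $1-o_j^2\ge\zeta$, each step gains at least $a_0\zeta/(32\Lambda)$. Thus $1-o_j^2<\zeta$ for some $j\le N$. It follows that
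$$
\langle x,H_\tau x\rangle-E\le2\Lambda\zeta+4\delta\le\varepsilon^2/4.
$$
Since $H_\tau$ has gap at least $\frac12$, the distance bound follows. ∎

### 5.2. Enumeration of environments

We may assume $\varepsilon\le1/100$. Put $a_0=\frac12r^{-3/2}$ and take $\delta,D,N$ from Lemma 5.2, with $\Lambda=Cd^C$ specified below.

For each $\tau\ne\bar\tau$, compute a truncated SVD of the real coefficient matrix $(H_{P\otimes P'})$. It has polynomially many nonzero rows and columns. The SVD gives Hermitian $m$-body operators $U_a$ on $L(\tau)$ and $U_a'$ on the complement with
$$
\Big\|H-\sum_{a=1}^{k'}U_a\otimes U'_a\Big\|\le\delta.
$$
In case (R), we have $k'\le k$. In case (P), Lemma 2.4 gives $k'\le C\log^2(d/\varepsilon)$. The numbers $k'$, $\|H\|$, $\|U_a\|$, and $\|U_a'\|$ are bounded by a polynomial in $d$ that does not depend on $\delta$. We take this bound as $\Lambda$.

An *environment* of $\tau$ is a tuple $b=(b_1,\dots,b_{k'})$ of Hermitian matrices of a common size $r'\le r$. The real and imaginary parts of their entries lie in $[-\Lambda,\Lambda]$ and are multiples of $\delta/(2r\Lambda^2)$. We set $H_{\tau,b}=\sum_aU_a\otimes b_a$. Rounding the compressions of the $U_a'$ to $\mathcal E$ shows that some environment $b^*$ satisfies
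$$
\|H_{\tau,b^*}-H_\tau\|\le2\delta.\tag{5.1}
$$
The root has a single environment, with $r'=1$ and Hamiltonian $H$.

The algorithm attaches a list of subspaces to every node. At a leaf, the list contains only $\mathbb C^n$. At a node $\tau=(\tau_1,\tau_2)$, it performs the following steps for each environment $b$.

1. Run through all pairs of subspaces from the lists of $\tau_1$ and $\tau_2$. For each pair, form all products $u_1\otimes u_2\otimes e_j$, where $u_1,u_2$ belong to orthonormal bases of the two subspaces and $e_j$ is a unit coordinate vector of $\mathbb C^{r'}$.
2. From each such product, perform $N$ steps of the truncated power method for $H_{\tau,b}$. Stop a run if it reaches the zero vector.
3. Among all iterates of all runs, keep a vector $x_{\tau,b}$ of least energy for $H_{\tau,b}$.
4. Add the span of the $r'$ slices of $x_{\tau,b}$ to the list of $\tau$.

The output is the vector kept at the root. We count arithmetic operations and charge the usual cubic cost for an SVD.

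**Theorem 5.3.** *Let $H$ have a unique ground state $\psi$ and gap at least $\Delta$, let $\bar\tau$ be a binary dimension tree, and let $0<\varepsilon<1$. In each of the following cases, a deterministic algorithm computes a normalized TTN $x$ on $\bar\tau$ with*
$$
\min_{\vartheta}\|x-e^{\mathrm i\vartheta}\psi\|\le\varepsilon,\qquad\langle x,Hx\rangle\le E_0+\varepsilon^2\Delta.
$$

*(i) If $H$ is $m$-body with $|H|_\infty\le g$ and TTNO rank at most $k$ on $\bar\tau$, the cost is at most $C(d/\varepsilon)^C$, where $C=C(n,m,k,g/\Delta)$.*

*(ii) If $H$ has the form (P) with any $\alpha\ge0$, and the sets $L(\tau)$ are intervals, the cost is at most $\exp(C\log^3(2d/\varepsilon))$, where $C=C(n,q,\alpha,\Delta)$.*

*Proof.* We show by induction that the list of every $\tau\ne\bar\tau$ contains a subspace whose orthogonal projection $\Pi_\tau$ satisfies $\|(I-\Pi_\tau)\psi\|\le0.03$. This is clear for leaves.

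Suppose that it holds for the children of $\tau$. Since $\psi_\tau$ is within $0.02$ of $\psi$, we have
$$
\|(I-\Pi_{\tau_1}\otimes\Pi_{\tau_2})\psi_\tau\|\le0.08.
$$
The corresponding starting vectors are orthonormal, and there are at most $r^3$ of them. One of them therefore has overlap at least $a_0$ with $\psi_\tau$. By (5.1) and Lemma 5.2, the vector $x_{\tau,b^*}$ is within $\varepsilon$ of $\psi_\tau$ up to a phase. After identifying $\mathbb C^{r'}$ with $\mathcal E$, it is thus within $0.03$ of $\psi$. The span of its slices is the required subspace. In particular, errors do not accumulate along the tree. At the root, the same argument gives the two asserted bounds.

Every stored vector has TTN rank at most $D$. Each $H_{\tau,b}$ is a sum of polynomially many Kronecker products. Applying it, truncating, orthogonalizing, and evaluating energies therefore take time polynomial in $d$ and $D$; see [7, 10]. Each node has at most $(Cr\Lambda^3/\delta)^{k'r^2+1}$ environments, and the number of runs per node is polynomial in this number. Finally, $\Lambda$, $1/\delta$, and $N$ are polynomial in $d/\varepsilon$. The bounds on $k'$ and $D_0$ give the stated costs. ∎

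## 6. Long-range spin systems

We now return to the Hamiltonian (1.1). As in [7], the HSS rank of $\beta$ is the largest rank of a block of $\beta_s=\beta+\beta^\top$ with rows in some $L(\tau)$ and columns outside it.

**Corollary 6.1.** *Let $H$ be given by (1.1) with real $\beta$ and Hermitian single-site operators. Suppose that $\|\mathcal A^{(i)}\|\le1$ and $\|\mathcal D^{(i)}\|+\sum_j|\beta_s(i,j)|\le g$ for all $i$. Assume that $\beta$ has HSS rank at most $k$ on $\bar\tau$, and that $H$ has a unique ground state with gap at least $\Delta$. Then, for fixed $n,k,g/\Delta$, the entanglement entropy across every $L(\tau)$ is bounded, and a TTN approximation with error $\varepsilon$ can be computed in time polynomial in $d/\varepsilon$.*

*Proof.* By [7, Corollary 4.2], the interaction has TTNO rank at most $k+2$. The single-site terms add at most two. Apply Theorems 4.3 and 5.3(i). ∎

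The same proof applies to a sum of boundedly many such interactions, which need not commute. Theorem 5.3(ii) covers the closed spin system of [7, §5.1] whenever it is gapped. For $\alpha>1$ it applies without modification, since $c_\alpha$ is then bounded. For $\alpha\le1$ it applies after Kac normalization.

**Remark 6.2.** For $\alpha<2$, decay of the couplings cannot replace the rank assumption in Theorem 5.3(i), unless $\mathsf{NP}=\mathsf{RP}$.

To see this, take a circuit with exactly one satisfying input. The usual quadratic penalties for gates [6] turn it into a multilinear quadratic polynomial $E(z)$ on $\{\pm1\}^N$. This polynomial has integer coefficients of polynomial size and a unique minimizer. Replace each $z_a$ by the average of $\sigma_z$ over a block of $\ell$ consecutive qubits. Add $\frac12(I-\sigma_z^{(i)}\sigma_z^{(i+1)})$ for all neighbors within a block.

A multilinear function on a cube attains its minimum at a vertex, and every domain wall costs one unit of energy. Hence the ground state is unique, encodes the minimizer, and has gap at least one. The couplings between blocks have size $\mathrm{poly}(N)/\ell^2$. If $\ell$ is a large enough power of $N$, all couplings are at most $|i-j|^{-\alpha}$ and the strength per site is bounded. The claim follows from the Valiant–Vazirani theorem [21], by which a polynomial-time algorithm for uniquely satisfiable instances implies $\mathsf{NP}=\mathsf{RP}$.

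**Remark 6.3.** The bound on $g/\Delta$ cannot be expected to be removable. For nearest-neighbor chains with an inverse-polynomial gap, finding the ground state is at least as hard as factoring, even if it is an MPS of polynomial rank [20].

Our results have two further limitations. First, the constant $r$ of Proposition 3.3 is not explicit. It enters the algorithm as a parameter and appears in the exponent of the cost, so Theorem 5.3 is a complexity statement rather than a practical method. For the same reason, we obtain no bound for Coulomb couplings without the factor $1/c_1$, where $g$ grows like $\log d$. Second, we do not know whether the cost in Theorem 5.3(ii) can be made polynomial for all $\alpha$.
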